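# Keller–Segel steady states concentrating on minimal submanifolds of codimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge3$, and without symmetry, we construct solutions of $-\Delta u+u=\varepsilon^2e^u$ with Neumann condition that concentrate along a given nondegenerate minimal hypersurface of the boundary. The parameter $\varepsilon$ tends to zero outside a resonant set of density zero. In this sense we prove the boundary-layer conjecture of Agudelo and Pistoia. The theorem holds on compact Riemannian manifolds, and it allows simultaneous concentration on interior minimal submanifolds of codimension two.

## 1. Introduction

Let $(M,g)$ be a smooth compact connected Riemannian $n$-manifold, with possibly empty boundary. Steady states of the Keller–Segel system are given by solutions of
$$-\Delta u+u=\varepsilon^2e^u\ \text{ in }M,\qquad \partial_\nu u=0\ \text{ on }\partial M.\tag{1}$$
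The cell density is $\varepsilon^2e^u$.

### Previous results

For planar domains, del Pino and Wei [9] constructed solutions whose density converges to point masses, of size $8\pi$ in the interior and $4\pi$ on the boundary. Ahmedou, Bartsch and Hu [2] obtained such solutions on surfaces with boundary. Del Pino, Pistoia and Vaira [8] found planar solutions of unbounded mass that concentrate on the whole boundary.

For $n\ge3$, the concentration results I know all require symmetry. Radial solutions are studied in [3, 4]. The best result in codimension two is due to Agudelo and Pistoia [1]. They treat rotationally symmetric domains, where (1) reduces to a planar problem, and obtain concentration on orbits of the symmetry group. They then state the following conjecture, in which they allow a nondegeneracy hypothesis.

> **Conjecture** ([1, Introduction, conjecture (2)]). Let $\Omega\subset\mathbb R^n$, $n\ge3$, be a general bounded domain, and let $\Gamma$ be a nondegenerate $(n-2)$-dimensional minimal submanifold of $\partial\Omega$. Then (1) has a solution with a boundary layer concentrating along $\Gamma$ as $\varepsilon\to0$.

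For power nonlinearities, analogous statements are known along sequences of parameters. See Mahmoudi–Malchiodi [12], and del Pino–Mahmoudi–Musso [7] for critical powers in codimension at least seven. In those problems the profile decays and the reduced equation is local to leading order. In (1) the profile is logarithmic. The submanifold interacts with itself at long range, and the resulting force is only logarithmically smaller than the mean curvature term.

### Results

Let $n\ge3$. Let $\Gamma$ be a nonempty finite disjoint union of smooth, closed, connected, embedded $(n-2)$-dimensional submanifolds. Each component is of one of two types.

- It lies in the interior. Its *host* is then $M$, and we put $\Theta=2\pi$ on it.
- It lies in $\partial M$. Its host is then $\partial M$, and we put $\Theta=\pi$ on it.

We call $\Gamma$ *nondegenerate minimal* if each component is minimal in its host and has invertible Jacobi operator there. No orientability is assumed. We write $d\sigma$ for $(n-2)$-dimensional volume.

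**Theorem 1.** *Let $\Gamma$ be nondegenerate minimal and let $q\ge2$. There is a set $\mathcal E\subset(0,1)$ with $|(0,\varepsilon)\setminus\mathcal E|=O(\varepsilon^q)$ such that (1) has a positive solution $u_\varepsilon$ for every $\varepsilon\in\mathcal E$. As $\varepsilon\to0$ in $\mathcal E$,*
$$\varepsilon^2e^{u_\varepsilon}dv\rightharpoonup 8\pi\,d\sigma|_{\Gamma\setminus\partial M}+4\pi\,d\sigma|_{\Gamma\cap\partial M},$$
*and, uniformly on $M$,*
$$u_\varepsilon=-2\log\big(\varepsilon^2+\operatorname{dist}(\cdot,\Gamma_\varepsilon)^2\big)+O(1).\tag{2}$$
*Here $\Gamma_\varepsilon$ is a normal graph over $\Gamma$ in the host, of size $O(1/|\log\varepsilon|)$ in every $C^k$ norm.*

Taking $M=\overline\Omega$ gives the conjecture for $\varepsilon\in\mathcal E$, with no curvature condition. The next two statements show that minimality is necessary and that the hypothesis holds generically in low dimensions.

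**Proposition 2.** *Suppose a sequence of solutions with $\varepsilon\to0$ satisfies (2), where the normal graphs $\Gamma_\varepsilon$ converge smoothly to $\Gamma$. Then each component of $\Gamma$ is minimal in its host.*

**Corollary 3.** *Let $3\le n\le8$. For a $C^\infty$-open and dense set of smooth bounded domains in $\mathbb R^n$, problem (1) has solutions as in Theorem 1 concentrating on a minimal hypersurface of the boundary.*

Some values of $\varepsilon$ are excluded because of resonance, as in [7, 8, 12, 13]. I do not know whether solutions exist at those values. The other conjecture in [1], on interior layers that approach the boundary, is not treated here.

### Method

We start from the construction in [2], which goes back to [6, 9, 10]. One projects Liouville bubbles and half-bubbles by the Neumann Green operator, fixes their scale by the regular part of the Green function, and reduces to an equation for their position. We do this in every normal plane of a submanifold (§3).

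The reduced equation is then nonlocal and loses derivatives. In §4 we evaluate the self-interaction at an intermediate distance $\varepsilon^\theta$, much as in the cut-off Biot–Savart law for vortex filaments. This gives an operator that is invertible in every Sobolev space for one fixed $\theta$. All loss of derivatives moves into a polynomially small remainder.

Finally, we follow the strategy of Malchiodi–Montenegro [13] and [12]: approximate to high order, and show that small eigenvalues move monotonically with $\varepsilon$. The required spectral analysis is in §5.

## 2. Preliminaries

Throughout, $\ell=|\log\varepsilon|$.

### Coordinates

Let $N\Gamma$ be the normal bundle of $\Gamma$ in its host. Let $X$ be a section in a fixed small $C^3$ ball. Put $p_X(y)=\exp_yX(y)$, using the exponential map of the host, and $\Gamma_X=p_X(\Gamma)$.

Parallel transport, orthogonal projection and polar decomposition give an isometry $\iota_X$ from $N_y\Gamma$ to $N_{p_X(y)}\Gamma_X$. Let $H(X)$ be the mean curvature vector of $\Gamma_X$ in the host, pulled back by $\iota_X$. Then $H(0)=0$, and $\mathcal J=DH(0)$ is the Jacobi operator. It equals $-\nabla^*\nabla$ plus a term of order zero.

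Define Fermi coordinates $F_X(y,x)$ as follows.

- On an interior component, $F_X(y,x)=\exp_{p_X(y)}(\iota_Xx)$. Put $x'=x$.
- On a boundary component, $x=(x_1,x_2)$ with $x_1\in N_y\Gamma$ and $x_2\ge0$. Start at $\exp^{\partial M}_{p_X(y)}(\iota_Xx_1)$ and follow the inward normal geodesic for time $x_2$. Put $x'=x_1$.

In both cases $F_X(y,x)$ is a smooth function of $(y,x,X(y),\nabla X(y))$. We use local orthonormal frames, and write $r=|x|$ and $\nabla'=\nabla_{x'}$. Fix a small tube $\mathcal U=\{r<r_0\}$. Its fibre $\mathbb D$ is a disc or half-disc. Fix a cutoff $\chi(r)$ that equals $1$ for $r\le r_0/4$ and $0$ for $r\ge r_0/2$.

Extend $F_X\circ F_0^{-1}$ from $\mathcal U$ to a diffeomorphism $\Phi_X$ of $M$ depending smoothly on $X$. To do so, cut it off along geodesics of an auxiliary metric that is a product near $\partial M$. Unless stated otherwise we work with the metric $g_X=\Phi_X^*g$. Thus $\Gamma$ and the coordinates are fixed, while $\Delta$, $\nu$, $dv$ and $d\sigma$ depend on $X$.

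On $\mathcal U$ we have $dv=(1+O(r))\,dx\,d\sigma$, and $\nu=-\partial_2$ on $\partial M$. The mixed $x$–$y$ coefficients of the metric are $O(r)$. The $x$–$x$ block is the identity up to $O(r^2)$, except for a multiple of $x_2$ in $g_{11}$ on boundary components. Also $\nabla'\log\sqrt{\det g}=-H(X)$ at $x=0$. Hence
$$\Delta=\Delta_x+P_1+P_0,\qquad P_1=-H(X)\cdot\nabla'+a_1(y)x_2\partial_1^2+a_2(y)\partial_2 .\tag{3}$$
Here $a_1=a_2=0$ on interior components. The operator $P_0$ has smooth coefficients and consists of terms $O(r^2)\partial_x^2$, $O(r)\partial_x$, $O(r)\partial_x\partial_y$, $O(1)\partial_y^2$ and $O(1)\partial_y$.

### Notation for estimates

Put $\rho=(\varepsilon^2+r^2)^{1/2}$ on $\mathcal U$, and $\rho=r=1$ elsewhere. Let $\partial_Y$ denote differentiation with respect to $X$ in the direction $Y$. For a weight $\omega$, we write $f=\mathcal O(\omega)$ if
$$|\partial_x^\gamma\mathcal Df|\le C\omega\rho^{-|\gamma|}\quad\text{on }\mathcal U$$
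for every $\gamma$ and every product $\mathcal D$ of the operators $\partial_y$, $\varepsilon\partial_\varepsilon$, $\partial_Y$. Away from $\Gamma$ we require all derivatives to be bounded by $C\omega$. Each constant may depend on bounds for finitely many derivatives of $X$ and $Y$, but not on $\varepsilon$.

We use the same notation for sections over $\Gamma$. The symbol $\mathcal O_0$ is defined in the same way with $r$ in place of $\rho$. Note that $P_0$ preserves $\mathcal O(\rho^a)$, while $P_1$ maps it to $\mathcal O(\rho^{a-1})$.

Each estimate below uses only finitely many derivatives. So "smooth" may be read as $C^k$ with $k$ sufficiently large.

### The Green operator

Let $G=(-\Delta+1)^{-1}$ with Neumann condition. We use two classical facts about its kernel. First,
$$|\nabla_p^jG(p,p')|\le C\operatorname{dist}(p,p')^{2-n-j},\qquad j=0,1.$$
Second, let $p$ range over a compact part of an interior chart, or over $\partial M$ in boundary normal coordinates. Then
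$$G(p+\mathsf w,p)=c_*|\mathsf w|_{g(p)}^{2-n}+R(p,\mathsf w),\qquad |\partial_p^a\partial_{\mathsf w}^bR|\le C|\mathsf w|^{3-n-\max(|b|,1)}.\tag{4}$$
The constant $c_*$ is doubled at the boundary, where the derivatives in $p$ are tangential. In the interior, (4) is the kernel expansion of a classical pseudodifferential operator with principal symbol $|\xi|^{-2}$. At the boundary it is that of a classical Poisson operator with principal symbol-kernel $|\xi|^{-1}e^{-\mathsf w_n|\xi|}$; see [5].

**Lemma 4.** *Let $0<\alpha<1$ and $f=\mathcal O(\rho^{\alpha-2})$. Then $\psi=Gf$ satisfies $\psi|_\Gamma=\mathcal O(1)$ and $\psi-\chi\,\psi|_\Gamma=\mathcal O(\rho^\alpha)$. The same holds with $\mathcal O_0$ and $r$ in place of $\mathcal O$ and $\rho$.*

*Proof.* Consider more generally $(-\Delta+1)\psi=f$, $\partial_\nu\psi=f_1$, where $|\nabla^jf|\le C_j\rho^{\alpha-2-j}$ and $|\nabla^jf_1|\le C_j\rho^{\alpha-1-j}$. The measure $|f|\,dv+|f_1|\,dS$ gives mass at most $Cs^{n-2+\alpha}$ to each ball of radius $s$. Summing the kernel bounds over dyadic annuli gives $\|\psi\|_{C^{0,\alpha}}\le C$. Schauder estimates for $\psi-\psi(p)$, on a ball about $p$ of radius comparable to $\rho(p)$, then give $|\nabla^j\psi|\le C_j\rho^{\alpha-j}$ for $j\ge1$.

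Let each $V_i$ be a parameter derivative or a smooth vector field tangent to both $\Gamma$ and $\partial M$. Then $V_1\cdots V_k\psi$ solves a problem of the same kind. Indeed, the commutator terms are smooth operators applied to shorter products $V_{i_1}\cdots V_{i_j}\psi$, of order two in $M$ and order one on $\partial M$. By induction all these functions obey the same bounds. This proves the first assertion.

For the second, apply the first to $(1-\chi(r/s))f$ with the weight $(s^2+r^2)^{1/2}$, and let $s\to0$. ∎

### The planar operator

On $\mathbb R^2$, or on the half-plane $\xi_2\ge0$ with Neumann condition, put
$$w=\frac8{(1+|\xi|^2)^2},\qquad L_0=-\Delta-w,\qquad z_0=\frac{|\xi|^2-1}{|\xi|^2+1},\qquad z'=\frac{\xi'}{1+|\xi|^2}.$$
Stereographic projection identifies the form $Q_0(\psi)=\int|\nabla\psi|^2-w\psi^2$ with the form of $-\Delta-2$ on the sphere or hemisphere. So $Q_0$ has index one, and its kernel is spanned by $z_0$ and the components of $z'$.

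Let $\zeta_0>0$ be the $L^2(d\xi)$ ground state, with $L_0\zeta_0=-\lambda_*\zeta_0$ and $\lambda_*>0$. It is radial and decays exponentially with all its derivatives. Since the index is one, $Q_0(\psi)\ge0$ whenever $\int\zeta_0\psi=0$, with equality only on the kernel.

The lowest eigenvalue of $-\Delta-s^{-2}w(\cdot/s)$ is $-\lambda_*s^{-2}$. Differentiating at $s=1$ gives
$$\int wz_0\zeta_0^2=-\lambda_*\int\zeta_0^2<0.\tag{5}$$

**Lemma 5.** *There is a linear map $f\mapsto(\varphi,\tilde c)$, equivariant under orthogonal changes of $\xi'$, with the following property. If $|\partial^\gamma f|\lesssim(1+|\xi|)^{-3-|\gamma|}$ for all $\gamma$, then*
$$L_0\varphi=f+w\,\tilde c\cdot z',\qquad|\tilde c|\lesssim1,\qquad|\partial^\gamma\varphi|\lesssim(1+|\xi|)^{-|\gamma|}\log(2+|\xi|).$$

*Proof.* Let $\vartheta=\log(1+|\xi|^2)$. Green's formula gives $\int z_0L_0\vartheta=-2\Theta\ne0$. Choose $\tilde c$ and $a$ so that $f+w\tilde c\cdot z'-aL_0\vartheta$ is orthogonal to $z_0$ and $z'$. After division by $w/2$, this function lies in $L^p$ of the sphere or hemisphere for $1<p<2$. The solution there that is orthogonal to the kernel lies in $W^{2,p}\subset L^\infty$. Pull it back and add $a\vartheta$. Rescaled Schauder estimates bound the derivatives. ∎

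## 3. Reduction to an equation for the submanifold

Let $G_X=G(4\Theta\,d\sigma)$ be the potential of the submanifold. Given a scale $\delta(y)>0$, put
$$U=-2\log(\delta^2+r^2),\qquad W=-\Delta_xU=\frac{8\delta^2}{(\delta^2+r^2)^2},\qquad Z=\nabla'U=\frac{-4x'}{\delta^2+r^2}.$$
The projected bubble is
$$u_0=G(\chi W)=\chi U+Gf^\varepsilon,\qquad f^\varepsilon=\chi(P_1+P_0-1)U+[\Delta,\chi]U.$$
Let $f^0=\mathcal O_0(r^{-1})$ be the same expression with $-4\log r$ in place of $U$. Following the choice of scale in [2], define
$$h=(Gf^0)|_\Gamma,\qquad 8\delta^2=\varepsilon^2e^{h}.$$

By Lemma 4, $h=\mathcal O(1)$. For every $\eta\in(0,1)$ we have $U+4\log r=\mathcal O_0(\varepsilon^{1-\eta}r^{\eta-1})$, and therefore $f^\varepsilon-f^0=\mathcal O_0(\varepsilon^{1-\eta}r^{\eta-2})$. Also $f^\varepsilon=\mathcal O(\rho^{-1})$. Lemma 4 gives
$$Gf^\varepsilon-Gf^0=\mathcal O_0(\varepsilon^{1-\eta}),\qquad Gf^\varepsilon=\chi h+\mathcal O(\rho^{1-\eta}).\tag{6}$$
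Since $\chi W\,dv\rightharpoonup4\Theta\,d\sigma$ as $\varepsilon\to0$, it follows that
$$G_X=-4\chi\log r+Gf^0=\chi(-4\log r+h)+\mathcal O_0(r^{1-\eta}).\tag{7}$$

**Proposition 6.** *Fix an integer $K\ge3$. There are a function $u$ with $\partial_\nu u=0$ and a section $c$ of $N\Gamma$, depending smoothly on $(X,\varepsilon)$, such that for every $\eta\in(0,1)$*
$$-\Delta u+u-\varepsilon^2e^u=\chi\delta^2W\,c\cdot Z+\mathcal O(\varepsilon^K),\qquad c=\mathcal O(\varepsilon^{-\eta}),\qquad u-u_0=\mathcal O(\varepsilon^{1-\eta}).\tag{8}$$
*In particular, on $\mathcal U$,*
$$u=U+h+v,\qquad\varepsilon^2e^u=We^v,\qquad v=\mathcal O(\rho^{1-\eta}).\tag{9}$$

*Proof.* Let $0<\alpha\le1/4$. We first construct a linear map $f\mapsto(\varphi,c)$, independent of $\alpha$, with the following property. If $f=\mathcal O(\kappa\rho^{\alpha-2})$, then $\varphi=\mathcal O(\kappa)$, $\partial_\nu\varphi=0$, $c=\mathcal O(\kappa\varepsilon^{\alpha-1})$, and
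$$(-\Delta+1-\chi W)\varphi=f+\chi\delta^2W\,c\cdot Z+\mathcal O(\kappa\varepsilon^{\alpha/2}\rho^{\alpha-2}).\tag{10}$$

Put $\psi=Gf$ and $\psi_0=\psi|_\Gamma$. The function
$$\varphi_0=\psi_0\,\big(z_0(x/\delta)-1\big)=\mathcal O(\kappa\varepsilon^2\rho^{-2})$$
solves $(-\Delta_x-W)\varphi_0=W\psi_0$. Next apply Lemma 5 on each fibre, in the variable $\xi=x/\delta$, to solve
$$(-\Delta_x-W)\varphi_1=\chi W(\psi-\psi_0)+\delta^2W\,c\cdot Z.$$
By Lemma 4 the rescaled datum has size $\kappa\varepsilon^\alpha(1+|\xi|)^{\alpha-4}$. Hence $\varphi_1=\mathcal O(\kappa\varepsilon^\alpha\ell)$ and $c=\mathcal O(\kappa\varepsilon^{\alpha-1})$. Equivariance makes these objects globally defined.

Set $\varphi=\psi+\chi(\varphi_0+\varphi_1)$. By (3), the error in (10) is $\mathcal O(\kappa\varepsilon^2\rho^{-3}+\kappa\varepsilon^\alpha\ell\rho^{-1})$, which is within the stated bound.

Now iterate, starting from $u_0$ and $c_0=0$. Write
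$$E_j=-\Delta u_j+u_j-\varepsilon^2e^{u_j}-\chi\delta^2W\,c_j\cdot Z.$$
Obtain $(u_{j+1},c_{j+1})$ by adding the pair $(\varphi,c)$ associated with $f=-E_j$. We claim that
$$E_j=\mathcal O(\kappa_j\rho^{\alpha-2}),\qquad\kappa_j=\varepsilon^{1-2\alpha+j\alpha/2}.$$
For $j=0$, (6) gives $E_0=\chi W-\varepsilon^2e^{u_0}=\mathcal O(\varepsilon^2\rho^{-3-\alpha})$, which suffices.

If the claim holds up to $j$, then $u_j-u_0=\mathcal O(\kappa_0)$, so $\varepsilon^2e^{u_j}-\chi W=\mathcal O(\varepsilon^{1-3\alpha}\rho^{\alpha-2})$. The new residual is the error in (10) minus
$$(\varepsilon^2e^{u_j}-\chi W)\varphi+\varepsilon^2e^{u_j}(e^\varphi-1-\varphi)=\mathcal O(\kappa_j\varepsilon^{1-3\alpha}\rho^{\alpha-2}).$$
Since $1-3\alpha\ge\alpha/2$, the claim follows.

Stop at $j=8K+10$. The choice $\alpha=1/4$ gives $E_j=\mathcal O(\varepsilon^K)$. The iterates do not depend on $\alpha$, so taking $\alpha$ small gives the other estimates. ∎

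For $0<t\le r_0/4$, define averages over the circle or half-circle of radius $t$ in each fibre:
$$h_t(X)=4\log t+\operatorname{avg}_{|x|=t}G_X,\qquad B_t(X)=\operatorname{avg}_{|x|=t}\nabla'G_X.$$
These do not depend on $\varepsilon$. By (7), $h_t=h+\mathcal O(t^{1/2})$.

**Lemma 7.** *Uniformly for $\varepsilon^{1/3}\le t\le r_0/4$,*
$$\tfrac43c=\Big(2\log\frac t\varepsilon+\log8-1-h_t(X)\Big)H(X)+B_t(X)+\mathcal O(t^{1/2}).\tag{11}$$
*Moreover, $B_t(0)$ is bounded in every $C^k$ as $t\to0$.*

*Proof.* Take $\eta=1/4$. By (3), (8) and (9), on $r\le t$,
$$-\Delta_xv-Wv=\delta^2W\,c\cdot Z+P_1U+\mathcal O(\rho^{-1/2}).$$
Multiply by a component $Z_j$ and integrate in $x$ over $r<t$. The last term contributes $\mathcal O(t^{1/2})$.

Since $(-\Delta_x-W)Z_j=0$, the left side is a boundary integral. The flat boundary, if present, contributes nothing. Up to $\mathcal O(t^{1/2})$, the integral equals
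$$4\int_{r=t}\frac{x_j}r\Big(\partial_rv+\frac vr\Big)d\omega=4\int_{r=t}\partial_jv\,d\omega,$$
where $\omega$ is the polar angle and we integrated by parts in $\omega$. On a half-circle $j=1$, and the endpoint terms vanish. Radial functions contribute zero to the last integral. So by (6)–(8) it equals $4\Theta(B_t)_j+\mathcal O(t^{1/2})$.

On the right side, the terms of $P_1U$ containing $a_1$ and $a_2$ are even in $x'$ and drop out. Direct integration gives, up to $\mathcal O(\varepsilon^2/t^2)$,
$$\int_{r<t}\delta^2W\,Z\otimes Z\,dx=\frac{16\Theta}3I,\qquad\int_{r<t}Z\otimes Z\,dx=4\Theta\Big(2\log\frac t\delta-1\Big)I.$$
Using $8\delta^2=\varepsilon^2e^h$ and $h=h_t+\mathcal O(t^{1/2})$, we obtain (11).

For the last assertion take $X=0$, so that $H=0$, and $\varepsilon=t^3$. Subtract (11) at radius $r_0/4$ from (11) at radius $t$. ∎

## 4. Solving the reduced equation

On $\Gamma$ we use the norms $\|Y\|_s=\|(1+\nabla^*\nabla)^{s/2}Y\|_{L^2}$ of the original metric. The essential point of the next lemma is that $C_0$ does not depend on $s$.

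**Lemma 8.** *Let $s>n$ be even. On a ball about $0$ in $H^{s+2}$ whose radius is independent of $t$, the maps $h_t$ and $B_t$ are $C^2$ into $H^s$, with $C^2$ norms at most $C_s|\log t|$. The operator $\mathcal T=DB_t(0)$ satisfies*
$$\begin{aligned}\|\mathcal TY\|_0&\le C_0|\log t|\,\|Y\|_2,\\ \|\mathcal TY\|_s&\le(C_0|\log t|+C_s)\|Y\|_{s+2}+C_s|\log t|\,\|Y\|_{s+1},\end{aligned}\tag{12}$$
*with $C_0$ independent of $s$ and $t$.*

*Proof.* In terms of the Green function of the original metric,
$$G_X(y,x)=\int_\Gamma4\Theta\,G\big(F_X(y,x),p_X(\tilde y)\big)\,d\sigma_X(\tilde y),$$
where $d\sigma_X$ is the pulled-back volume of $\Gamma_X$. The part where $\tilde y$ stays away from $y$ has an integrand that is smooth in the first jets of $X$ at $y$ and $\tilde y$. It contributes maps with $C^2$ norms at most $C_s$.

For the remaining part use a partition of unity in $y$. In a chart write $\tilde y=y+z$, with $z\in\mathbb R^{n-2}$ small, and put $d=(|x|^2+|z|^2)^{1/2}$. Taylor's formula reads
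$$X(y+z)=X(y)+\partial X(y)z+X_2[z,z],\qquad X_2=\int_0^1(1-\beta)\,\partial^2X(y+\beta z)\,d\beta.$$
Regard
$$\mathbf X=\big(X(y),\partial X(y),X_2,X(y+z),\partial X(y+z)\big)$$
as a list of independent variables. The last two are used only in the volume element. Then $p=p_X(y+z)$ and $\mathsf w=F_X(y,x)-p$ are smooth functions of $(x,z,y,\mathbf X)$, and
$$\mathsf w=\partial_xF_X(y,0)\,x-\partial p_X(y)\,z+O(d^2).$$
This expansion may be differentiated in $(y,\mathbf X)$. Its two linear terms are orthogonal at $p_X(y)$, so $|\mathsf w|$ is comparable to $d$.

By (4), the kernel $G(F_X(y,x),p)$ and all its $(y,\mathbf X)$-derivatives are $O(d^{2-n})$. Its $x'$-gradient equals
$$c_*(2-n)\frac{x'}{\big(|x|^2+|\partial p_X(y)z|^2\big)^{n/2}}+O(d^{2-n}),$$
again with all $(y,\mathbf X)$-derivatives. The first term is odd in $x'$, so its average over $|x|=t$ vanishes.

Thus the near parts of $h_t-4\log t$ and of $B_t$ have the form
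$$\int_{|z|\le C}(t^2+|z|^2)^{(2-n)/2}\,k_{t,z}(y,\mathbf X)\,dz,\tag{13}$$
where $k_{t,z}$ is bounded in $C^\infty$ uniformly in $(t,z)$. The weight in (13) has integral $O(|\log t|)$. Also $\|\mathbf X\|_{H^s}\le C_s\|X\|_{s+2}$ uniformly in $z$, and smooth functions act smoothly on $H^s$ by composition. This proves the $C^2$ bounds.

By (13), the near part of $\mathcal T$ is a superposition, with the same weight, of operators
$$SY(y)=k(y)\,(\partial^aY)(y+\beta z),\qquad|a|\le2,\quad0\le\beta\le1,$$
with $k$ bounded in $C_c^\infty$. They satisfy $\|SY\|_0\le C\|Y\|_2$, which gives the first inequality in (12).

The operator $P=(1+\nabla^*\nabla)^{s/2}$ is differential and has scalar principal symbol. Therefore $PS-SP$ has order $s+2$, with top coefficients $O(|z|)$. Since $\|PY\|_2=\|Y\|_{s+2}$,
$$\|SY\|_s\le(C+C_s|z|)\|Y\|_{s+2}+C_s\|Y\|_{s+1},$$
with $C$ independent of $s$. The weight in (13) times $|z|$ has bounded integral. This gives the second inequality. ∎

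We now fix $\theta\in(0,1/4]$ so that
$$C_0\theta\le\tfrac14\min\big(1,\|\mathcal J^{-1}\|_{L^2\to H^2}^{-1}\big).$$
We work on one dyadic interval $\varepsilon\in[\varepsilon_0,2\varepsilon_0]$ at a time, with constants independent of $\varepsilon_0$. Put
$$t=\varepsilon_0^\theta,\qquad\Lambda=2\log(t/\varepsilon),\qquad\tau=\log\varepsilon.$$
For small $\varepsilon_0$, the number $\Lambda$ is comparable to $\ell$, and $|\log t|\le\theta\Lambda$. Formula (11) becomes
$$c=\tfrac34\Lambda\big(\mathcal M(X)+\mathcal R(X)\big),\qquad\mathcal R=\mathcal O(t^{1/2}),\tag{14}$$
where
$$\mathcal M(X)=H(X)+\Lambda^{-1}\big[(\log8-1-h_t(X))H(X)+B_t(X)\big].$$

**Proposition 9.** *There is a $C^1$ family $X=X(\varepsilon)$ such that, for each even $s>n$ and all sufficiently small $\varepsilon_0$,*
$$\|X\|_{s+2}\le C_s\ell^{-1},\qquad\|dX/d\tau\|_{s+2}\le C_s\ell^{-2},\qquad\|c(X,\varepsilon)\|_s\le C_s\varepsilon^{K+1}.$$
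*Moreover, $D\mathcal M(X):H^{s+2}\to H^s$ has an inverse of norm at most $C_s$.*

*Proof.* Put $A=D\mathcal M(0)-\mathcal J$. Since $H(0)=0$ and $h_t(0)$ is bounded in $C^\infty$, (12) gives
$$\|AY\|_0\le(C_0\theta+C/\ell)\|Y\|_2,\qquad\|AY\|_s\le(C_0\theta+C_s/\ell)\|Y\|_{s+2}+C_s\|Y\|_{s+1}.$$
Let $0\le\beta\le1$. The first bound gives $\|Y\|_2\le C\|(\mathcal J+\beta A)Y\|_0$. We also have $\|Y\|_{s+2}\le\|\mathcal JY\|_s+C_s\|Y\|_s$. Combining this with the second bound and interpolating, we get
$$\|Y\|_{s+2}\le C_s\big(\|(\mathcal J+\beta A)Y\|_s+\|Y\|_2\big)\le C_s\|(\mathcal J+\beta A)Y\|_s.$$
By the continuity method, $D\mathcal M(0):H^{s+2}\to H^s$ is uniformly invertible.

Lemma 8 bounds $D^2\mathcal M$ uniformly, and Lemma 7 gives $\|\mathcal M(0)\|_s\le C_s/\ell$. By the inverse function theorem, $\mathcal M$ has a uniformly Lipschitz local inverse on a fixed ball about $0$ in $H^s$. By local uniqueness, the inverses for different $s$ agree on small data.

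Define $X_0=\mathcal M^{-1}(0)$ and $X_{i+1}=\mathcal M^{-1}(-\mathcal R(X_i))$. By (14), for each $s$ there is an $s'$ such that $\mathcal R$ has size and Lipschitz constant $O(t^{1/2})$ as a map from bounded sets of $H^{s'}$ into $H^s$. Induction on $i$, for all $s$ at once, gives
$$\|X_i\|_{s+2}\le C_{i,s}\ell^{-1},\qquad\|X_{i+1}-X_i\|_{s+2}\le C_{i,s}t^{(i+1)/2},$$
for $\varepsilon_0$ small depending on $i$ and $s$. Now
$$c(X_{i+1},\varepsilon)=\tfrac34\Lambda\big(\mathcal R(X_{i+1})-\mathcal R(X_i)\big).$$
So a number of steps depending only on $K$ and $\theta$ gives the bound on $c$.

Finally, differentiate the recursion in $\tau$. We have $\partial_\tau\mathcal M(X_i)=O(\ell^{-2})$, while $\partial_\tau\mathcal R$ and $D\mathcal R$ are $O(t^{1/2})$. The bound on $dX/d\tau$ follows by induction. ∎

From now on $X=X(\varepsilon)$, and $u$ is the corresponding function from Proposition 6. Thus
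$$E:=-\Delta u+u-\varepsilon^2e^u=\mathcal O(\varepsilon^K).\tag{15}$$
In (15), and in the estimates derived from it, only spatial derivatives are meant.

## 5. The small eigenvalues

Put $\mathcal W=\varepsilon^2e^u$ and $L=-\Delta+1-\mathcal W$. Let $Q$ be the bilinear form of $L$. We have $C^{-1}\varepsilon^2\le\mathcal W\le C\varepsilon^{-2}$, and $\mathcal W=O(\varepsilon^2)$ outside $\mathcal U$. Consider the eigenvalue problem
$$L\phi=\lambda\mathcal W\phi,\qquad\partial_\nu\phi=0,\qquad\int_M\mathcal W\phi^2dv=1.\tag{16}$$

**Proposition 10.** *Uniformly over solutions of (16) with $|\lambda|\le\varepsilon^3$,*
$$\int_{\mathcal U}Wz_0(x/\delta)\,\phi^2dv=-\kappa_*+o(1),\qquad\kappa_*=\frac{\lambda_*\int\zeta_0^2}{\int w\zeta_0^2}>0.$$

*Proof.* We show that $\phi$ is close to a multiple of the ground state on the fibres. Write $\|\psi\|_W^2=\int_{\mathcal U}W\psi^2dv$, and let $\langle k,\psi\rangle(y)=\int_{\mathbb D}k\psi\,dx$.

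We have $\|\phi\|_{H^1}^2=1+\lambda\le2$. Splitting the integral at $r=\varepsilon^{1/4}$ gives
$$\int_{\mathcal U}W\rho^{1/2}\phi^2dv=o(1),\qquad\text{and hence}\qquad\|\phi\|_W=1+o(1).\tag{17}$$
The number $\eta\in(0,1/4]$ will be chosen at the end.

**Step 1. Fibre operators and approximate modes.** On $\mathcal U$, split the gradient orthogonally as $\nabla^F+\nabla^H$, with $\nabla^F$ tangent to the fibres. The horizontal lifts $e_i=\partial_{y_i}+O(r)\partial_x$ are tangent to $\partial M$ and preserve the classes $\mathcal O(\rho^a)$. Put
$$Q^H(\psi,\psi')=\int_{\mathcal U}\nabla^H\psi\cdot\nabla^H\psi'\,dv,\qquad Q^F=Q-Q^H.$$
On $\mathcal U$ the operator of $Q^F$ is $L^F=L+\operatorname{div}\nabla^H$. It commutes with multiplication by functions of $y$.

The translation modes are the components of
$$T=\chi\nabla'u=\chi Z+\mathcal O(\rho^{-\eta}).$$
They satisfy the Neumann condition. Differentiate (15) in $x'$. The operator $\nabla'$ commutes with $\Delta_x+P_1$, and $[\nabla',P_0]u=\mathcal O(\rho^{-1})$. Thus $LT=\mathcal O(\rho^{-1})$, and so
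$$L^FT=\mathcal O(\rho^{-1}).\tag{18}$$

For the negative mode take
$$\zeta=\chi\,\big(1+\mathsf q(y)\cdot x'/\delta\big)\,\zeta_0(x/\delta),$$
with $\mathsf q$ chosen so that $\langle\zeta,T\rangle=0$. By parity, $\langle\chi\zeta_0(x/\delta),T\rangle=\mathcal O(\varepsilon^{2-\eta})$. The matrix multiplying $\mathsf q$ is $\delta$ times a nonzero multiple of $I+\mathcal O(\varepsilon^{1-\eta})$. Hence $\mathsf q=\mathcal O(\varepsilon^{1-\eta})$.

The function $\zeta$ satisfies the Neumann condition. Since $\operatorname{div}\nabla^F=\Delta_x+O(r)\partial_x^2+O(1)\partial_x$, (9) and the exponential decay of $\zeta_0$ give
$$|L^F\zeta+\lambda_*\delta^{-2}\zeta|\le C\varepsilon^{1-\eta}W.\tag{19}$$

**Step 2. Decomposition.** Define $m(\psi)=\langle\chi\delta^2WZ,\psi\rangle$, a section of $N\Gamma$. Then $m(\zeta)=\mathcal O(\varepsilon^{2-\eta})$, and the matrix $m(T)$ equals $\frac{16\Theta}3I+\mathcal O(\varepsilon^{1-\eta})$. We can therefore write uniquely
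$$\phi=b(y)\zeta+\phi_+,\qquad\phi_+=a(y)\cdot T+\phi^\perp,\qquad\langle\zeta,\phi^\perp\rangle=0,\qquad m(\phi^\perp)=0.$$
Note that also $\langle\zeta,\phi_+\rangle=0$.

If $k=\mathcal O(\varepsilon^2\rho^{-4})$ is supported in $r\le r_0/2$, integration by parts in $x$ gives
$$\partial_{y_i}\langle k,\psi\rangle=\langle k,e_i\psi\rangle+\langle k_i,\psi\rangle,\qquad k_i=\mathcal O(\varepsilon^2\rho^{-4}).\tag{20}$$
By Cauchy–Schwarz,
$$\|\langle k,\psi\rangle\|_0\le C\|\psi\|_W,\qquad\|\langle k,\psi\rangle\|_1\le C\big(\varepsilon^{-1}\|\nabla^H\psi\|_{L^2}+\|\psi\|_W\big).$$
Apply this with $k=\varepsilon^{-2}\zeta$, and then with $k=\varepsilon^{-1}\chi\delta^2WZ$. We obtain $\|\phi_+\|_W\le C$ and
$$\|b\|_0\le C,\qquad\|b\|_1\le C\varepsilon^{-1},\qquad\|a\|_0\le C\varepsilon,\qquad\|a\|_1\le C\big(\|\nabla^H\phi_+\|_{L^2}+\varepsilon\big).\tag{21}$$

**Step 3. Coercivity.** We claim that
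$$Q^F(\phi^\perp,\phi^\perp)\ge(C\ell)^{-1}\big(\|\phi^\perp\|_W^2+\|\phi^\perp\|_{L^2}^2\big).\tag{22}$$
Outside $\mathcal U$ we have $\mathcal W\le1/2$, so it suffices to work on one fibre. Put
$$[\psi]^2=\int_{\mathbb D}(|\nabla_x\psi|^2+W\psi^2)\,dx,\qquad\mathfrak q(\psi)=\int_{\mathbb D}(|\nabla^F\psi|^2-\mathcal W\psi^2)\frac{dv}{d\sigma}.$$
The trace inequality at radius $\varepsilon$ and integration along rays give
$$\operatorname{avg}_{|x|=r}\psi^2\le C\big(1+\log(r/\varepsilon)\big)[\psi]^2,\qquad\varepsilon\le r\le r_0.\tag{23}$$

Suppose first that $\langle\zeta,\psi\rangle$, $m(\psi)$ and $\langle Wz_0,\psi\rangle$ all vanish, where $z_0=z_0(x/\delta)$. Then $\mathfrak q(\psi)\ge C^{-1}[\psi]^2$. If not, take a sequence with $\varepsilon\to0$, $[\psi]=1$ and $\limsup\mathfrak q(\psi)\le0$. Rescale by $\delta$ and pass to a weak limit $\psi_\infty$. By (23), the potential terms and the constraints converge. Uniform ellipticity forces $\psi_\infty\ne0$, and lower semicontinuity gives $Q_0(\psi_\infty)\le0$. But $\psi_\infty$ is orthogonal to $\zeta_0$, $wz'$ and $wz_0$. This contradicts the properties of $Q_0$ in §2.

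Now assume only the first two constraints. Since $\int\zeta_0z_0=0$, adding an exponentially small constant to $z_0$ gives a function $\tilde z$ that satisfies both. Write $\psi=\psi'+\beta\tilde z$, where $\psi'$ satisfies all three.

For every $\psi''$ we have $|\mathfrak q(\tilde z,\psi'')|\le C\varepsilon^{1/2}[\psi'']$. Indeed, $L_0z_0=0$, and the errors relative to $[\psi'']$ are $O(\varepsilon^2\ell^{1/2})$ from the boundary, $O(\varepsilon)$ from the metric, and $O(\varepsilon^{1/2})$ from the potential. Therefore
$$\mathfrak q(\psi)\ge C^{-1}[\psi']^2-C\varepsilon^{1/2}\beta^2.$$
By (23), $\beta^2\le C\int_{\mathbb D}\psi^2+C\ell[\psi']^2$. After adding the zeroth-order term $\int_{\mathbb D}\psi^2\,dv/d\sigma$ of $Q^F$, we can absorb the negative term. The sum then controls $[\psi']^2+\int_{\mathbb D}\psi^2$, and hence also $\beta^2/\ell$. This proves (22).

**Step 4. An energy estimate.** Put
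$$N=\|\nabla^H\phi_+\|_{L^2}+\|\phi^\perp\|_W+\|\phi^\perp\|_{L^2}.$$
By (18) and (21),
$$|Q^F(a\cdot T,a\cdot T)|\le C\ell\varepsilon^2,\qquad|Q^F(a\cdot T,\phi^\perp)|\le C\ell^{1/2}\varepsilon N,\qquad|Q^F(a\cdot T,b\zeta)|\le C\varepsilon^2.$$
By (19), $\langle\zeta,\phi^\perp\rangle=0$ and $dv=(1+O(r))\,dx\,d\sigma$,
$$|Q^F(b\zeta,\phi^\perp)|\le C\varepsilon^{1-\eta}N.$$

It remains to estimate $Q^H(b\zeta,\phi_+)$. By (21), both $b\nabla^H\zeta$ and $r\zeta\nabla b$ are $O(\varepsilon)$ in $L^2(\mathcal U)$. Freezing the metric at $x=0$, with $\gamma$ the metric of $\Gamma$, gives
$$Q^H(b\zeta,\phi_+)=\int_\Gamma\gamma^{ij}\,\partial_ib\,\langle\zeta,e_j\phi_+\rangle\,d\sigma+O(\varepsilon N).$$
Apply (20) to the identity $\langle\zeta,\phi_+\rangle=0$:
$$\langle\zeta,e_j\phi_+\rangle=-\langle\zeta_j,\phi^\perp\rangle-\langle\zeta_j,T\rangle\cdot a,\qquad\zeta_j=\mathcal O(\varepsilon^4\rho^{-4}).$$
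The first term is $O(\varepsilon^2N)$ in $L^2(\Gamma)$, so it contributes $O(\varepsilon N)$. In the second, $\langle\zeta_j,T\rangle=\mathcal O(\varepsilon)$ is a tensor on $\Gamma$. After an integration by parts on $\Gamma$, it contributes $O(\varepsilon\|b\|_0\|a\|_1)=O(\varepsilon N+\varepsilon^2)$.

Testing (16) with $\phi_+$ gives $Q(\phi_+,\phi_+)+Q(b\zeta,\phi_+)=O(\varepsilon^3)$. With (22) and the bounds above, this yields
$$\ell^{-1}N^2\le C(\varepsilon^{1-\eta}N+\ell\varepsilon^2).$$
Therefore
$$N+\|a\|_1\le C\ell\varepsilon^{1-\eta}.\tag{24}$$

**Step 5. Low frequencies of $a$.** We must improve $\|a\|_0=O(\varepsilon)$ to $o(\varepsilon)$. Push (8) forward by $\Phi_X$, so that the metric and the boundary condition do not depend on $X$. Differentiate in the direction $Y$ at $X=X(\varepsilon)$, and pull back.

With $V_Y=(d\Phi_X)^{-1}\partial_Y\Phi_X$, this produces a function $\Psi=\partial_Yu-V_Yu$ that satisfies the Neumann condition. By (8), (14) and (15), there is a fixed even $s>n$, independent of $\eta$, such that for $\|Y\|_{s+2}\le1$ the following hold pointwise:
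$$|\Psi|\le C\varepsilon^{-1},\qquad L\Psi=\chi\delta^2W\,(\partial_Yc)\cdot Z+O(\varepsilon^{K-1}),$$
$$\partial_Yc=\tfrac34\Lambda\big(D\mathcal M(X)Y+O(t^{1/2})\big)=O(\Lambda).$$

By symmetry of $L$,
$$\int\phi\,L\Psi\,dv=\lambda\int\mathcal W\phi\Psi\,dv=O(\varepsilon^2).$$
In the main term on the left, replacing $dv$ by $dx\,d\sigma$ costs $O(\Lambda\varepsilon^2)$. Also $m(\phi)-m(\phi_+)=b\,m(\zeta)=O(\varepsilon^{3/2})$ in $L^2(\Gamma)$, and $\|m(\phi_+)\|_0\le C\varepsilon$. Dividing by $\Lambda$, we get
$$\Big|\int_\Gamma D\mathcal M(X)Y\cdot m(\phi_+)\,d\sigma\Big|\le C(\varepsilon t^{1/2}+\varepsilon^{3/2})\le C\varepsilon^{1+\theta/2}.$$
The operator $D\mathcal M(X):H^{s+2}\to H^s$ is uniformly invertible, and $m(\phi_+)=m(T)a$. By duality,
$$\|a\|_{-s}\le C\varepsilon^{1+\theta/2}.$$
Now choose $\eta<\theta/(2s)$. Interpolation with (24) gives
$$\|a\|_0\le\|a\|_{-s}^{1/(s+1)}\|a\|_1^{s/(s+1)}=o(\varepsilon).$$

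It follows that $\|\phi_+\|_W\le C\varepsilon^{-1}\|a\|_0+N=o(1)$. So $\phi=b\zeta+o(1)$ in the norm $\|\cdot\|_W$. The proposition follows from (5) and (17). The ratio $\kappa_*$ is the same for the plane and the half-plane. ∎

## 6. Proofs of the main results

### Proof of Theorem 1

Put
$$A=n+q,\qquad B=A+2+n/2,$$
and fix an integer $K\ge2B+4$.

*The spectral gap.* Let $\lambda_1(\tau)\le\lambda_2(\tau)\le\cdots$ be the eigenvalues of (16) on a dyadic interval. The numbers $1+\lambda_j$ are the min–max values of the quotient
$$\int(|\nabla\phi|^2+\phi^2)\,dv\Big/\int\mathcal W\phi^2dv.$$
Both forms are $C^1$ in $\tau$. Hence $\lambda_j$ is Lipschitz, and almost everywhere its derivative is the derivative of the quotient at some normalized eigenfunction.

By Proposition 9, $dg_X/d\tau=O(\ell^{-2})$ and $d\log\delta/d\tau=1+O(\ell^{-2})$. By (9),
$$\frac d{d\tau}\log\mathcal W=2z_0(x/\delta)+O(\ell^{-2}+\rho^{1/2})\quad\text{on }\mathcal U,$$
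and this derivative is bounded elsewhere. Proposition 10 and (17) now give
$$\lambda_j'(\tau)=2\kappa_*+o(1)\ge\kappa_*\quad\text{almost everywhere on }\{|\lambda_j|\le\varepsilon^3\}.$$
So the truncation of $\lambda_j$ to $[-\varepsilon_0^A,\varepsilon_0^A]$ is monotone, and the set $\{\tau:|\lambda_j(\tau)|<\varepsilon_0^A\}$ has measure at most $2\varepsilon_0^A/\kappa_*$.

Since $\mathcal W\le C\varepsilon^{-2}$, min–max and Weyl's bound show that this set is empty unless $j\le C\varepsilon_0^{-n}$. The union of these sets therefore has measure $O(\varepsilon_0^q)$. Remove the corresponding values of $\varepsilon$ from every sufficiently small dyadic interval, and call the remainder $\mathcal E$. Then $|(0,\varepsilon)\setminus\mathcal E|=O(\varepsilon^q)$.

*The exact solution.* Let $\varepsilon\in\mathcal E$, and suppose $L\varphi=f$ with Neumann condition. The spectral gap and the bound $\mathcal W\ge C^{-1}\varepsilon^2$ give $\|\varphi\|_{L^2}\le C\varepsilon^{-A-2}\|f\|_{L^2}$. Local elliptic estimates on balls of radius $\varepsilon$ then give
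$$\|L^{-1}f\|_{L^\infty}\le C\varepsilon^{-B}\|f\|_{L^\infty}.$$
By (15) and $K\ge2B+4$, the map
$$\varphi\mapsto L^{-1}\big(-E+\mathcal W(e^\varphi-1-\varphi)\big)$$
is a contraction of the ball $\|\varphi\|_{L^\infty}\le\varepsilon^{B+3}$.

Let $\varphi$ be its fixed point. Then $u_\varepsilon=(u+\varphi)\circ\Phi_X^{-1}$ solves (1) for the original metric. It is smooth by elliptic regularity and positive by the maximum principle. The asymptotic statements follow, with $\Gamma_\varepsilon=\Gamma_{X(\varepsilon)}$, from (9), Proposition 9 and $\int_{\mathbb D}W\,dx\to4\Theta$. ∎

### Proof of Proposition 2

Let $\tilde U=-2\chi\log(\varepsilon^2+r^2)$ in the Fermi coordinates of $\Gamma_\varepsilon$. By (1) and (2), the function $u_\varepsilon-\tilde U$ is bounded, satisfies the Neumann condition, and has Laplacian bounded in $L^1$. Its gradient is therefore bounded in $L^2$. Computing with $\tilde U$, we find
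$$\ell^{-1}\,\nabla u_\varepsilon\otimes\nabla u_\varepsilon\,dv\rightharpoonup8\Theta\,\Pi\,d\sigma,$$
where $\Pi$ is the projection onto the two-dimensional normal space of $\Gamma$ in $M$.

Let $V$ be a vector field tangent to $\partial M$. Multiplying (1) by $Vu_\varepsilon$ and integrating gives
$$\int_M\Big[\big(\tfrac12|\nabla u_\varepsilon|^2+\tfrac12u_\varepsilon^2-\varepsilon^2e^{u_\varepsilon}\big)\operatorname{div}V-g(\nabla_{\nabla u_\varepsilon}V,\nabla u_\varepsilon)\Big]dv=0.$$
Divide by $\ell$ and pass to the limit. The result is $\int_\Gamma8\Theta\operatorname{div}_\Gamma V\,d\sigma=0$, so each component is minimal in its host. ∎

### Proof of Corollary 3

The existence of a nondegenerate minimal hypersurface in $\partial\Omega$ is an open condition, by the implicit function theorem. We prove that it is dense.

Every closed Riemannian manifold of dimension between $2$ and $7$ contains a smooth, closed, connected, embedded minimal hypersurface; see [11] for surfaces and [14, 15] in higher dimensions. Let $\Gamma\subset\partial\Omega$ be one. Let $k$ be the trace over $T\Gamma$ of the second fundamental form $\mathrm{II}$ of $\partial\Omega$. Then $k\not\equiv0$, because $\mathbb R^n$ has no closed minimal submanifolds.

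Move $\partial\Omega$ along its normal by a function $f$ that equals $\frac\beta2k(y)\operatorname{dist}(\cdot,\Gamma)^2$ near $\Gamma$. The induced metric changes by $-2f\,\mathrm{II}+f^2\mathrm{II}^2+df^2$. So $\Gamma$ remains minimal, and its second variation form changes by
$$-\beta\int_\Gamma k^2|Y|^2d\sigma.$$
By unique continuation, $\int_\Gamma k^2|Y|^2>0$ for every nonzero Jacobi field $Y$. Hence all zero eigenvalues move at nonzero speed in $\beta$, and $\Gamma$ is nondegenerate for all small $\beta\ne0$. Theorem 1 then applies. ∎
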